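\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\meas}{\mathrm{meas}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Measurable cohomology of isometric actions of lattices}
\author{Claude}
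\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group of real rank $r\ge 2$, acting minimally and isometrically on a compact metric space $X$. We compute the Feldman--Moore cohomology of the action in all degrees below $r$. For every countable coefficient group $A$, we prove that
\[
H^k(\Gamma,L^0(X,A))\cong H^k_\Gamma(X,A)\qquad(k<r),
\]
where the right hand side is the equivariant cohomology of the topological space $X$. We also treat coefficients in the circle $\T$. For instance, if $n\ge5$ and $\cR$ is the orbit equivalence relation of $\SL_n(\Z)$ on $\SL_n(\hat\Z)$, then $H^2(\cR,\T)$ is the direct limit of the Schur multipliers of the congruence subgroups. It is a countable torsion group containing $\Q/\Z$. For suitable lattices acting on $\SU(n)$, the same group is finitely generated of rank one.
\end{abstract}

\maketitle
\tableofcontents

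\section{Introduction}

Suppose that a countable group $\Gamma$ acts on a standard probability space $(X,\mu)$ and preserves the measure. For an abelian Polish group $A$, let $L^0(X,A)$ be the $\Gamma$-module of measurable maps $X\to A$, taken modulo null sets. The \emph{measurable cohomology} of the action is
\[
H^k_\meas(X,A)=H^k(\Gamma,L^0(X,A)).
\]
When the action is essentially free, this depends only on the orbit equivalence relation $\cR$, and is written $H^k(\cR,A)$. Feldman and Moore \cite{FM} showed that the Cartan inclusions of von Neumann algebras with relation $\cR$ are classified by $H^2(\cR,\T)$, up to automorphisms of $\cR$. Here $\T=\R/\Z$.

It is a long-standing problem to calculate these groups in degrees $k\ge2$. In this paper we solve it, below the rank, for isometric actions of lattices in simple Lie groups.

\subsection{}
A great deal is known in degree one. The closest result to ours is Ioana's theorem \cite{Ioana}: for an ergodic profinite action of a group with property (T), each $1$-cocycle with countable target is cohomologous to one defined on a finite quotient of $X$. Furman \cite{Furman} gives a version of the argument for translations on other compact groups.

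In degree two, the cohomology vanishes if $\cR$ is treeable (see \cite[Corollary 2.4]{Kida}). Beyond that, the survey \cite{Furman} describes the higher groups as mysterious. Popa \cite[\S6.6]{Popa} asked about them for Bernoulli actions, and Jiang \cite{Jiang} found lower bounds on $H^2$ for certain weakly mixing algebraic actions. Gohla and Thom \cite{GT} proved cosystolic inequalities with measurable coefficients for some cocompact $p$-adic lattices. I know of no published calculation of $H^2(\cR,\T)$ for a free action of an infinite group with property (T).

\subsection{}
Our answer is that, in low degrees, measurable cohomology agrees with a purely topological invariant. Here is the most concrete case.

\begin{theorem}\label{thm-SL}
Let $n\ge5$, and let $\cR$ be the orbit equivalence relation of $\SL_n(\Z)$ acting by translation on $\SL_n(\hat\Z)$. Then
\[
H^2(\cR,\T)\cong\varinjlim_\Upsilon H^2(\Upsilon,\T),
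\]
the limit being over the subgroups of finite index in $\SL_n(\Z)$. This is a countable torsion group. It contains a copy of $\Q/\Z$, and it has infinitely many elements of each order $m\ge2$.
\end{theorem}

The last sentence comes from Hill's work \cite{Hill} on the direct limit. His classes define central extensions of arithmetic groups which are not residually finite. The theorem says that these classes remain non-zero measurably, and that the direct limit accounts for every measurable class.

\subsection{}
The proof has two parts. One shows that a cocycle with small support is the coboundary of a cochain with small support. For finite quotients of sufficiently thick affine buildings, this is the cosystolic expansion of Evra and Kaufman \cite{EK} (see also \cite{DD}). We need it for real lattices, which may have cusps, and for arbitrary measure preserving actions. We use random maps to the Tits boundary, an idea of Leuzinger and Young \cite{LY} which is related to Gromov's random fillings \cite{Gromov}. As in the work of Bader and Sauer \cite{BS}, the cusps are controlled by polynomial filling inequalities.

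The other part is a comparison of three complexes of functions defined near the diagonal of $X^{j+1}$. Working near the diagonal is the idea of Ioana's proof in degree one. The use of sheaves to study measurable cochains goes back to Wigner \cite{Wigner}.

\section{Statement of results}

From now on $G$ is a connected simple linear Lie group of real rank $r\ge2$, and $\Gamma$ is any lattice in $G$. By an \emph{isometric action} we mean an action of $\Gamma$ by isometries on a compact metric space $X$, with dense orbits. The closure $L$ of the image of $\Gamma$ in the isometry group is compact and transitive on $X$. We give $X$ its $L$-invariant probability measure $\mu$. Every ergodic action with discrete spectrum has this form.

Let $H^k_\Gamma(X,A)$ be the equivariant cohomology of the constant sheaf $A$. If $X$ is a manifold, this is the singular cohomology of the Borel construction $E\Gamma\times_\Gamma X$. If $X=\varprojlim\Gamma/\Gamma_i$ is profinite, it is the cohomology of $\Gamma$ with values in the locally constant functions on $X$. By Shapiro's lemma this is $\varinjlim H^k(\Gamma_i,A)$, as in \cite[\S4.1]{Hill}.

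\begin{theorem}\label{thm-main}
For every isometric action and every countable abelian group $A$, there is a natural map
\[
H^k_\Gamma(X,A)\to H^k_\meas(X,A),
\]
compatible with the maps from $H^k(\Gamma,A)$. It is bijective for $k<r$ and injective for $k=r$. Each class in its image is represented by a cocycle whose values are simple functions on $X$.
\end{theorem}

This is proved in section 4, apart from a result on cocycles with small support, which occupies section 5.

\subsection{Coefficients in the circle}

\begin{theorem}\label{thm-circle}
For every isometric action and every $k\le r-2$, there is an exact sequence
\begin{multline*}
H^k_\Gamma(X,\Z)\to H^k(\Gamma,\R)\to H^k_\meas(X,\T)\\
\to H^{k+1}_\Gamma(X,\Z)\to H^{k+1}(\Gamma,\R).
\end{multline*}
In particular, if $r\ge4$ and $H^2(\Gamma,\R)=H^3(\Gamma,\R)=0$, then
\[
H^2_\meas(X,\T)\cong H^3_\Gamma(X,\Z).
\]
\end{theorem}

The proof is in section 6.

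\begin{proof}[Proof of Theorem \ref{thm-SL}]
By the congruence subgroup property, $\SL_n(\hat\Z)$ is the profinite completion of $\SL_n(\Z)$. The results recalled in \S\ref{unitary} give $H^j(\Upsilon,\R)=0$ for $j=1,2,3$ and for every $\Upsilon$ of finite index. Hence $H^2(\Upsilon,\T)\cong H^3(\Upsilon,\Z)$, and this group is finite. The isomorphism now follows from Theorem \ref{thm-circle}, and the limit is countable and torsion.

Write $\bar H^j(A)=\varinjlim H^j(\Upsilon,A)$. Every character of $\Upsilon$ has finite order, so $\bar H^1(\T)=0$. Therefore the $m$-torsion in $\bar H^2(\T)$ is $\bar H^2(\Z/m)$. By \cite[Theorem 3]{Hill}, this has infinitely many elements of order $m$. By \cite[Theorem 6]{Hill}, the group $\varprojlim_t\bar H^2(\Z/l^t)$ is non-zero for each prime $l$. It is the Tate module of $\bar H^2(\T)$, so $\bar H^2(\T)$ contains $\Q_l/\Z_l$ for each $l$.
\end{proof}

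\subsection{Connected spaces}
Let $x\mapsto\bar x$ be the automorphism of $\Z[\sqrt[4]2]$ which changes the sign of $\sqrt[4]2$, and put
\[
\Gamma_n=\{g\in\SL_n(\Z[\sqrt[4]2]) : g^{t}\bar g=1\}.
\]
This is a cocompact lattice in $\SL_n(\R)$. Sending $\sqrt[4]2$ to $i\sqrt[4]2$ embeds it densely in $\SU(n)$.

\begin{corollary}
Let $n\ge6$, and let $\cR$ be the orbit equivalence relation of $\Gamma_n$ on $\SU(n)$. Then
\[
H^2(\cR,\T)\cong\Z\oplus H^3(\Gamma_n,\Z),
\]
and the second summand is finite. For the action on the sphere $S^{2n-1}$, only the finite summand occurs.
\end{corollary}

\begin{proof}
By \S\ref{unitary}, the groups $H^j(\Gamma_n,\Z)$ are finite for $j=2,3,4$. The space $\SU(n)$ is $2$-connected and has $H^3=\Z$, so the spectral sequence of the Borel construction gives
\[
0\to H^3(\Gamma_n,\Z)\to H^3_{\Gamma_n}(\SU(n),\Z)\to\Z\to H^4(\Gamma_n,\Z).
\]
For the sphere, the term $\Z$ is replaced by $0$. Now apply Theorem \ref{thm-circle}.
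\end{proof}

\subsection{Central extensions}
The injectivity in Theorem \ref{thm-main} already has content in rank two.

\begin{corollary}
Let $\tilde\Gamma$ be a central extension of $\Gamma$ by a finite group $A$. Then $\tilde\Gamma$ is residually finite if and only if its class vanishes in $H^2_\meas(X,A)$ for some isometric action.
\end{corollary}

\begin{proof}
The group $\tilde\Gamma$ is residually finite exactly when the extension splits over a subgroup of finite index. In that case a finite set $X$ will do.

Conversely, suppose that the class vanishes in $H^2_\meas(X,A)$. By Theorem \ref{thm-main} it vanishes in $H^2_\Gamma(X,A)$, and so in $H^2_\Gamma(L,A)$. By continuity of sheaf cohomology, we may replace $L$ by a Lie quotient. After passing to a subgroup of finite index, we may assume that $L$ is connected. It is then semi-simple, because $\Gamma$ has finite abelianization. The fundamental group $\Gamma'$ of $E\Gamma\times_\Gamma L$ is the pullback to $\Gamma$ of the universal cover $\tilde L$. Since $H^2(\Gamma',A)$ injects into $H^2_\Gamma(L,A)$, the extension splits over $\Gamma'$. The image of $\Gamma'$ in the compact Lie group $\tilde L$ is finitely generated and linear, hence residually finite. So a subgroup of finite index in $\Gamma'$ meets the finite group $\pi_1(L)$ trivially. It maps isomorphically onto a subgroup of finite index in $\Gamma$, over which the extension splits.
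\end{proof}

\begin{remark}
Some hypothesis on $\Gamma$ is needed. For a dense free subgroup of $\SU(n)$, the group $H^2_\meas(\SU(n),\T)$ is zero, whereas $H^3_\Gamma(\SU(n),\Z)=\Z$. Our method does not determine $H^2(\cR,\T)$ in Theorem \ref{thm-SL} when $n$ is $3$ or $4$.
\end{remark}

\section{Background material}

Let $K$ be a maximal compact subgroup of $G$, and let $\cX=G/K$ be the symmetric space, with base point $o$. The letter $C$ denotes positive constants, which may change from line to line. They depend only on $G$, $\Gamma$ and auxiliary choices made once and for all.

\subsection{Cochains and their supports}
The group $\Gamma$ has a classifying space with finite skeleta (see \cite{BoSe} for the non-uniform case, where $\Gamma$ is arithmetic). Fix a finite simplicial complex with fundamental group $\Gamma$ whose universal cover $E$ is $r$-connected. Distinct faces of a simplex of $E$ lie in distinct $\Gamma$-orbits. We orient the simplices invariantly. Let $E_k$ be the set of $k$-simplices, and let $\Sigma_k\subset E_k$ be a set of orbit representatives. We write $\|\cdot\|_1$ for the $\ell^1$ norm on the integral chains $C_k(E)$.

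In degrees at most $r$, the cohomology of $\Gamma$ may be computed from equivariant cochains on $E$. Consider any measure preserving action on a standard probability space $(X,\mu)$. A $k$-cochain with values in $L^0(X,A)$ is then a measurable function
\[
c:E_k\times X\to A,\qquad c(\gamma\sigma,\gamma x)=c(\sigma,x).
\]
We extend it linearly in the first variable. For an invariant Borel set $S\subset E_k\times X$, put $S_x=\{\sigma:(\sigma,x)\in S\}$. If the action is ergodic, the \emph{size} of $S$ is
\[
|S|=\sum_{\sigma\in\Sigma_k}\mu\{x:\sigma\in S_x\}.
\]
In general, $|S|$ is the essential supremum of this quantity over the ergodic components. The size $|c|$ of a cochain is the size of the set where it is non-zero. We have $|c+c'|\le|c|+|c'|$ and $|\delta c|\le C|c|$.

\subsection{Unitary representations}\label{unitary}
There is a constant $\kappa>0$ such that
\begin{equation}\label{decay}
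|\langle gv,w\rangle|\le Ce^{-\kappa\, d(o,go)}\|v\|\,\|w\|\qquad(g\in G)
\end{equation}
whenever $v$ and $w$ are $K$-fixed vectors in a unitary representation of $G$ with no non-zero invariant vector \cite{Cowling}, \cite{Oh}.

Let $m$ be the invariant probability measure on $\Gamma\backslash G$, and let $D_t$ be the set of $\Gamma g$ with $d(go,\Gamma o)>t$. If $d(o,ao)=t-1$, then right translation by $a$ moves the complement of $D_1$ off $D_t$. Applying \eqref{decay} to the indicator functions of these two sets, minus their means, gives
\begin{equation}\label{cusp}
m(D_t)\le Ce^{-\kappa t}.
\end{equation}

We also use the following theorem, but only for real and circle coefficients.

\begin{theorem}[Bader--Sauer \cite{BS}]\label{thm-BS}
If $V$ is a unitary representation of $\Gamma$ with $V^\Gamma=0$, then $H^k(\Gamma,V)=0$ for $k<r$.
\end{theorem}

In particular, for $k<r$, the group $H^k(\Gamma,\R)$ is unchanged on passing to a subgroup of finite index. If $\Gamma$ is $\SL_n(\Z)$ or a cocompact lattice in $\SL_n(\R)$, then $H^k(\Gamma,\R)\cong H^k(\SU(n)/\SO(n),\R)$ for $k\le n-2$; see \cite{BS} and \cite{BW} respectively. For $n\ge5$ the right hand side is zero when $1\le k\le4$.

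\subsection{Filling inequalities}
The word metric on $\Gamma$ is quasi-isometric to the distance in $\cX$ between orbit points \cite{LMR}. Moreover, for $2\le j\le r-1$, each $(j-1)$-cycle $\alpha$ in $E$ bounds a chain of norm at most $C\|\alpha\|_1^C$. For cocompact lattices this follows from non-positive curvature. For the others it is a theorem of Leuzinger and Young \cite{LY}.

\begin{lemma}\label{theta}
There is an equivariant, augmentation preserving chain map $\theta:\Z[\Gamma^{j+1}]\to C_j(E)$, defined on the standard resolution for $j\le r-1$, such that
\[
\|\theta(\gamma_0,\dots,\gamma_j)\|_1\le C\Big(1+\max_{i,i'}d(\gamma_io,\gamma_{i'}o)\Big)^C.
\]
\end{lemma}

\begin{proof}
It is enough to define $\theta$ when $\gamma_0=1$. In degree $0$ choose a vertex, and in degree $1$ choose a shortest edge path. In higher degrees choose a filling of $\theta\partial(\gamma_0,\dots,\gamma_j)$ of least norm. The bound follows by induction from the two facts above.
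\end{proof}

\subsection{The Tits boundary}\label{tits}
A reference for this subsection is \cite[II.9, II.10]{BH}. The boundary $\partial\cX$ with its Tits metric $d_T$ is a spherical building of dimension $r-1$. It is a CAT(1) space of diameter $\pi$. If $\rho$ and $\rho'$ are the unit speed rays from $x$ to $\xi$ and from $x'$ to $\xi'$, then convexity of the metric gives
\begin{equation}\label{rays}
d(\rho(R),\rho'(R))\le d(x,x')+R\,d_T(\xi,\xi').
\end{equation}

Each point of $\partial\cX$ has a \emph{type} in the model chamber $\Delta$, a spherical simplex of dimension $r-1$. The type map is $G$-invariant and $1$-Lipschitz. The antipodes of a point of type $t$ have type $\iota t$, where $\iota$ is the opposition involution. If $p$ has type $t$, then by extending a geodesic from $p$ through $\xi$ to length $\pi$ we obtain
\begin{equation}\label{antipode}
d_T(p,\xi)\le\pi-d_\Delta(\operatorname{type}\xi,\iota t).
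\end{equation}

The set of chambers is $G/P$, where $P$ is a minimal parabolic subgroup. It carries a $K$-invariant probability measure $\nu$. The pairs of opposite chambers form a single open conull $G$-orbit in $(G/P)^2$. Such a pair $(\omega,\omega')$ lies in a unique apartment, whose chambers we label $w(\omega,\omega')$, with $w$ in the Weyl group. Each map $(\omega,\omega')\mapsto w(\omega,\omega')$ is $G$-equivariant. It is therefore a submersion, and pulls back null sets to null sets.

\section{Proof of Theorem \ref{thm-main}}

We assume the following result until section 5. In degree $0$, its conclusion means that $c=0$.

\begin{theorem}\label{thm-small}
There are constants $\epsilon_0,C>0$ with the following property. Let $\Gamma$ act on a standard probability space $X$, preserving the measure, and let $A$ be a countable abelian group or $\R$. If $k<r$ and $c$ is a $k$-cocycle with values in $L^0(X,A)$ such that $|c|\le\epsilon_0$, then
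\[
c=\delta b\qquad\text{with}\qquad|b|\le C|c|.
\]
If $A=\R$ and $c$ is bounded, then $b$ may be taken with values in $L^2(X)$.
\end{theorem}

\subsection{Functions near the diagonal}
Fix an isometric action on $X$ and a countable abelian group $A$. Let $X^j_\epsilon$ be the set of tuples $(x_0,\dots,x_j)$ of diameter less than $\epsilon$. It is an open $\Gamma$-invariant subset of $X^{j+1}$, and we give it the product measure. The modules
\[
\sC^j=\varinjlim_{\epsilon\to0}L^0(X^j_\epsilon,A)
\]
form a complex under the Alexander--Spanier differential
\[
df(x_0,\dots,x_{j+1})=\sum_i(-1)^if(x_0,\dots,\hat x_i,\dots,x_{j+1}).
\]
Call a function \emph{rectangular} if it is a finite $A$-linear combination of indicator functions of products $B_0\times\dots\times B_j$ of Borel sets. The germs of rectangular functions form a subcomplex $\sB^\bullet\subset\sC^\bullet$. We write $\HH^k$ for the hypercohomology of $\Gamma$ with values in a complex of modules.

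\begin{lemma}\label{resolution}
The inclusion induces isomorphisms
\[
\HH^k(\sB^\bullet)\cong\HH^k(\sC^\bullet)\cong H^k_\Gamma(X,A)\qquad(k\ge0).
\]
\end{lemma}

\begin{proof}
Consider the presheaves $V\mapsto L^0(V^{j+1},A)$ on $X$, and their subpresheaves of rectangular functions. A non-empty open set $V$ has positive measure. Suppose that $df=0$ on $V^{j+2}$. If $j=0$ then $f$ is constant. If $j>0$ then, by Fubini's theorem, $f(x_*,\,\cdot\,)$ is a primitive of $f$ for almost every $x_*\in V$. It is rectangular if $f$ is. Hence both complexes sheafify to equivariant resolutions of the constant sheaf $A$.

Given an open cover of $X$, choose a finite Borel partition $(B_i)$ such that each closure $\bar B_i$ lies in a member $V_i$ of the cover. Multiplication by the functions $1_{B_i}(x_0)$ is a partition of unity on each of our sheaves. They are therefore fine, and so acyclic.

It remains to identify the global sections. A section represented by $f_i$ on $V_i$ is represented globally by $\sum_i1_{B_i}(x_0)f_i$, where $f_i$ is extended by zero. By Lebesgue's covering lemma, a function on $X^{j+1}$ gives the zero section exactly when it vanishes almost everywhere on some $X^j_\epsilon$. The two complexes of global sections are therefore $\sC^\bullet$ and $\sB^\bullet$.
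\end{proof}

Since $\sC^0=L^0(X,A)$, projection onto degree zero gives a map
\[
H^k_\Gamma(X,A)\cong\HH^k(\sC^\bullet)\to H^k_\meas(X,A).
\]
This is the map in Theorem \ref{thm-main}. It factors through $H^k(\Gamma,\sB^0)$, which proves the assertion about simple functions.

\subsection{Negligible germs}
For $f\in\sC^j$ and small $\epsilon$, put
\[
|f|_\epsilon=\operatorname*{ess\,sup}_{\mathbf x\in X^j_\epsilon}\ \lambda\{l\in L:f(l\mathbf x)\ne0\},
\]
where $\lambda$ is the Haar probability measure on $L$. Call $f$ \emph{negligible} if $|f|_\epsilon\to0$ as $\epsilon\to0$. The face maps commute with $L$, so the negligible germs form a subcomplex $\sN^\bullet$ of $\Gamma$-modules. Since $L$ is transitive on $X$, a non-zero function of $x_0$ alone is never negligible. In particular $\sN^0=0$.

\begin{lemma}\label{negligible}
We have $\HH^k(\sN^\bullet)=0$ for $k\le r$.
\end{lemma}

\begin{proof}
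As the complex begins in degree $1$, it is enough to show that $H^k(\Gamma,\sN^j)=0$ for $k<r$. A $k$-cocycle $c$ with values in $\sN^j$ is given by finitely many germs. It is therefore represented by a cocycle on some $X^j_\epsilon$.

The ergodic components of $X^j_\epsilon$ are the invariant measures on the $L$-orbits. So the size of the restriction of $c$ to $X^j_\epsilon$ tends to zero with $\epsilon$, and we may assume that it is at most $\epsilon_0$. On the diagonal, $c$ vanishes almost everywhere. Apply Theorem \ref{thm-small} on each of the invariant sets
\[
X^j_{\epsilon/2^i}\setminus X^j_{\epsilon/2^{i+1}}\qquad(i\ge0)
\]
which has positive measure. The sizes of the resulting primitives tend to zero as $i\to\infty$. Together they form a primitive of $c$ with values in $\sN^j$.
\end{proof}

Regarding elements of $L^0(X,A)$ as functions of $x_0$, define
\[
\sS^j=L^0(X,A)\oplus\sN^j\subset\sC^j.
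\]

\begin{lemma}\label{sandwich}
The modules $\sS^j$ form a subcomplex of $\sC^\bullet$ containing $\sB^\bullet$. Projection onto degree zero induces a map
\[
\HH^k(\sS^\bullet)\to H^k_\meas(X,A),
\]
which is bijective for $k<r$ and injective for $k=r$.
\end{lemma}

\begin{proof}
Let $u$ be a measurable map from $X$ to a countable set, and let $\eta>0$. By Lusin's theorem, $u$ is continuous on a compact set $X'$ of measure greater than $1-\eta$. For small $\epsilon$, it is constant on the subsets of $X'$ of diameter less than $\epsilon$. Hence for every $\mathbf x\in X^j_\epsilon$,
\begin{equation}\label{lusin}
\lambda\{l:u(lx_0)=\dots=u(lx_j)\}\ge1-(j+1)\eta.
\end{equation}
It follows that $f(x_i)-f(x_0)$ is negligible for all $f\in L^0(X,A)$. So $\sS^\bullet$ is a subcomplex, and $\sS^\bullet/\sN^\bullet$ is the complex
\[
L^0(X,A)\xrightarrow{\ 0\ }L^0(X,A)\xrightarrow{\ 1\ }L^0(X,A)\xrightarrow{\ 0\ }\cdots.
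\]
Projection of this complex onto degree zero is a quasi-isomorphism. The last assertion now follows from Lemma \ref{negligible}.

A rectangular function has the form $F(u(x_0),\dots,u(x_j))$, where $u$ takes finitely many values. By \eqref{lusin}, its difference from the function $F(u(x_0),\dots,u(x_0))$ is negligible. Thus $\sB^\bullet\subset\sS^\bullet$.
\end{proof}

\subsection{Conclusion}
For $k\le r$, consider the maps
\[
\HH^k(\sB^\bullet)\xrightarrow{\ \alpha\ }\HH^k(\sS^\bullet)\xrightarrow{\ \beta\ }\HH^k(\sC^\bullet)\xrightarrow{\ \pi\ }H^k_\meas(X,A).
\]
By Lemma \ref{resolution}, $\beta\alpha$ is bijective, so $\beta$ is surjective. By Lemma \ref{sandwich}, $\pi\beta$ is injective, so $\beta$ is bijective. The same lemma now shows that $\pi$ is injective for $k\le r$ and bijective for $k<r$. This proves Theorem \ref{thm-main}. \qed

\section{A result on cocycles with small support}

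We now prove Theorem \ref{thm-small}. Fix $k\le r-1$. The plan is to push the $k$-skeleton of $E$ a long distance $R$, in a way which depends on $x$, until it misses almost all of the support of the cocycle. None of the constants $C$ depends on $R$; constants which do are written $C_R$.

\subsection{Random maps to the boundary}
To each simplex $\sigma$ of dimension at most $k$ we attach a random chamber $z_\sigma\in G/P$. These variables are independent, and $z_{\gamma\sigma}$ has law $\gamma_*\nu$ when $\sigma$ is one of our orbit representatives. The law of the family $z=(z_\sigma)$ is then $\Gamma$-invariant. We say that an object attached to $\sigma$ and $z$ is \emph{local} if it depends only on the variables $z_\tau$ with $\tau\subseteq\sigma$, in a Borel manner.

\begin{lemma}\label{boundary}
For almost every $z$, one can define a map $\Phi_z:E^{(k)}\to\partial\cX$, and a list of chambers $\Omega_z(\sigma)$ for each simplex, so that the following hold.
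\begin{enumerate}
\item The map $\Phi_z|_\sigma$ and the list $\Omega_z(\sigma)$ are local, and are equivariant in $(\sigma,z)$.
\item The map $\Phi_z|_\sigma$ is $C$-Lipschitz for $d_T$. Its image is covered by the chambers in $\Omega_z(\sigma)$.
\item The length of $\Omega_z(\sigma)$ does not depend on $z$, and the law of each entry is absolutely continuous with respect to $\nu$.
\item For each point $e$, the type of $\Phi_z(e)$ does not depend on $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the skeleta. A vertex $v$ is sent to the barycentre of $z_v$, and $\Omega_z(v)$ consists of $z_v$.

Suppose that $\Phi_z$ has been defined on $\partial\sigma$. The set of types of points of $\Phi_z(\partial\sigma)$ does not depend on $z$. It is a Lipschitz image of a complex of dimension at most $r-2$, so it is a proper closed subset of $\Delta$. Choose $t\in\Delta$, depending only on the orbit of $\sigma$, with $\iota t$ outside this subset. Let $p$ be the point of type $t$ in $z_\sigma$. By \eqref{antipode}, the set $\Phi_z(\partial\sigma)$ lies in a ball about $p$ whose radius is less than $\pi$ and independent of $z$. Send the barycentre of $\sigma$ to $p$, and extend radially along geodesics. Comparison with the unit sphere shows that the extension is $C$-Lipschitz.

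Let $\omega$ be an entry in the list of a proper face of $\sigma$. It is independent of $z_\sigma$, so these two chambers are almost surely opposite. The geodesics just used from $p$ to points of $\omega$ then lie in the apartment spanned by $\omega$ and $z_\sigma$. Let $\Omega_z(\sigma)$ consist of all the chambers $w(\omega,z_\sigma)$, as $w$ and $\omega$ vary. This gives (1) and (2), and (3) follows from \S\ref{tits}. Finally, (4) holds because $G$ is transitive on pairs of opposite chambers.
\end{proof}

We call $z$ \emph{generic} if all the pairs of chambers in this proof are opposite. This is a conjunction of local conditions, each of probability one.

\subsection{Random chain maps}
Fix an equivariant map $f:E\to\cX$ which is Lipschitz on each simplex. For generic $z$ and $e\in E^{(k)}$, let $f_z(e)$ be the point at distance $R$ along the ray from $f(e)$ to $\Phi_z(e)$. By \eqref{rays}, the map $f_z$ is $CR$-Lipschitz on each simplex.

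Subdivide $E^{(k)}$ barycentrically $\lceil C\log R\rceil$ times, so that the image of each small simplex has diameter at most $1$. Each original simplex is cut into at most $R^C$ pieces. For each vertex $e$ of the subdivision, choose $\gamma_z(e)\in\Gamma$ with $\gamma_z(e)o$ as close as possible to $f_z(e)$. We break ties on orbit representatives by a fixed enumeration of $\Gamma$, and extend equivariantly. Define
\[
\phi_z(\sigma)=\sum\pm\,\theta(\gamma_z(e_0),\dots,\gamma_z(e_j)),
\]
where $\sum\pm(e_0,\dots,e_j)$ is the subdivision of the $j$-simplex $\sigma$, with the usual barycentric ordering of vertices.

Then $\phi_z$ is an augmentation preserving chain map from $C_\bullet(E)$ to itself, defined in degrees at most $k$. It is local, and equivariant in $(\sigma,z)$. If $\sigma$ is an orbit representative, then all the points $\gamma_z(e)o$ with $e\in\sigma$ lie within distance $2R+C$ of $o$. Hence $\phi_z(\sigma)$ takes only finitely many values as $z$ varies, and Lemma \ref{theta} gives
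\begin{equation}\label{mass}
\|\phi_z(\sigma)\|_1\le R^C.
\end{equation}

We say that a chain \emph{meets} a set of simplices if one of them occurs in it with non-zero coefficient. For an invariant Borel set $S\subset E_k\times X$, let
\[
p(\sigma,x)=\operatorname{Prob}\big(\phi_z(\sigma)\text{ meets }S_x\big).
\]

\begin{lemma}\label{spread}
Let $\eta>0$. For all sufficiently large $R$, the following holds for every action $X$ and every $S$ with $|S|\le e^{-2\kappa R}$. The set $S^*=\{(\sigma,x):p(\sigma,x)>\eta\}$ satisfies
\[
|S^*|\le e^{-\kappa R}|S|.
\]
\end{lemma}

\begin{proof}
The definition of $S^*$ does not involve the measure, so we may assume that the action is ergodic. Then $G$ acts ergodically, on the right, on the probability space $Y=\Gamma\backslash(G\times X)$. We write $m$ for its measure. Fix $\sigma\in\Sigma_k$, and a compact neighbourhood $U$ of $1\in G$ which injects into $\Gamma\backslash G$.

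Let $\mathfrak a^+$ be the closed Weyl chamber corresponding to $P$. Choose a set $N\subset\exp\mathfrak a^+$ of at most $CR^r$ elements, such that $No$ is a $1$-dense subset of the points of $\exp(\mathfrak a^+)o$ at distance $R$ from $o$. Let $g\in U$ and $e\in\sigma$. The point $\Phi_z(e)$ lies in some chamber of $\Omega_z(\sigma)$, which we may write as $guP$ with $u\in K$. By \eqref{rays}, there is an $a\in N$ with
\begin{equation}\label{near}
d(f_z(e),guao)\le C_0,
\end{equation}
for a constant $C_0$ independent of $R$.

Put $t=\sqrt R+2C_0+2$. Let $F\subset Y$ be the set of classes of pairs $(g,x)$ such that $\theta(\gamma_0,\dots,\gamma_k)$ meets $S_x$ for some $\gamma_0,\dots,\gamma_k$ with $d(\gamma_io,go)\le t$. For each $g$ there are at most $e^{Ct}$ such tuples. Lemma \ref{theta} therefore gives
\begin{equation}\label{sizeF}
m(F)\le e^{C\sqrt R}|S|.
\end{equation}
Let $D\subset Y$ be the preimage of $D_{\sqrt R}$. Both $F$ and $D$ are $K$-invariant.

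For $g\in U$ and $x\in X$, let $Q(g,x)$ be the set of chambers $guP$ such that $(gua,x)\in F\cup D$ for some $a\in N$. We claim that if $\phi_z(\sigma)$ meets $S_x$, then $\Omega_z(\sigma)$ has an entry in $Q(g,x)$. Indeed, some term $\theta(\gamma_z(e_0),\dots,\gamma_z(e_k))$ meets $S_x$. Apply \eqref{near} to $e_0$. If $(gua,x)\notin D$, then each $f_z(e_i)$ is within $\sqrt R+C_0+1$ of $\Gamma o$. So each $\gamma_z(e_i)o$ is within $t$ of $guao$, and $(gua,x)\in F$. This proves the claim.

For a function $\psi$ on $Y$, put
\[
\cT\psi(y)=\sum_{a\in N}\int_K\psi(yua)\,du.
\]
The $g_*\nu$-measure of $Q(g,x)$ is at most $\cT1_F(g,x)+\cT1_D(g,x)$. The measures $g_*\nu$ with $g\in U$ are uniformly comparable to $\nu$. By the claim and Lemma \ref{boundary}(3), there is therefore an $\eta'>0$, independent of $R$, $X$ and $S$, such that
\[
p(\sigma,x)>\eta\ \implies\ \cT1_F(g,x)+\cT1_D(g,x)>2\eta'\quad\text{for all }g\in U.
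\]

The function $\cT1_D$ does not depend on $x$. By \eqref{cusp}, its integral is at most $CR^re^{-\kappa\sqrt R}$. So for large $R$ it is at most $\eta'$ on at least half of $U$. Chebyshev's inequality now gives
\[
\tfrac12m(U)\,\eta'^2\,\mu\{x:p(\sigma,x)>\eta\}\le\|\cT1_F\|_2^2.
\]
Applying \eqref{decay} to the $K$-fixed vector $1_F-m(F)$, we get
\[
\|\cT1_F\|_2\le CR^r\big(m(F)+e^{-\kappa R}m(F)^{1/2}\big).
\]
By \eqref{sizeF} and our hypothesis on $|S|$, the square of the right hand side is at most $e^{C\sqrt R-2\kappa R}|S|$. Summing over $\sigma\in\Sigma_k$ and taking $R$ large proves the lemma.
\end{proof}

\subsection{Choosing the chambers}
Let $\tau_1,\dots,\tau_s$ represent the orbits of simplices of dimension at most $k$. Let $q\ge1$ bound the number of simplices containing any given simplex. We take $\eta=\frac12(2q)^{-s}$ in Lemma \ref{spread}.

\begin{lemma}\label{choose}
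There is an equivariant Borel map $x\mapsto z(x)$, with generic values, such that $\phi_{z(x)}(\sigma)$ does not meet $S_x$ whenever $(\sigma,x)\notin S^*$.
\end{lemma}

\begin{proof}
We choose the functions $z_{\tau_i}(x)$ in order, and set
\[
z_{\gamma\tau_i}(x)=\gamma z_{\tau_i}(\gamma^{-1}x).
\]
Let $p_i(\sigma,x)$ be the probability that $\phi_z(\sigma)$ meets $S_x$, when the variables in the first $i$ orbits have their chosen values and the others are still random. Thus $p_0=p$. We arrange that
\[
p_i\le2q\,p_{i-1},
\]
and that $z$ remains almost surely generic after each step.

A simplex has at most one face in the orbit of $\tau_i$. By locality and equivariance, at step $i$ we need only consider the simplices containing $\tau_i$. For such a $k$-simplex $\sigma$, the number $p_{i-1}(\sigma,x)$ is the mean of $p_i(\sigma,x)$ over the possible values of $z_{\tau_i}$. By Markov's inequality, the required bound excludes a set of values of measure at most $1/2q$. By Fubini's theorem, genericity excludes a null set. So for each $x$, the permitted values have measure at least $1/2$. The large section uniformization theorem \cite[Corollary 18.7]{Kechris} provides a Borel choice.

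At the end, $p_s$ takes only the values $0$ and $1$. Outside $S^*$ it is at most $(2q)^s\eta=1/2$, so it is zero there.
\end{proof}

\subsection{The iteration}
Fix $R$ so large that Lemma \ref{spread} applies, and that
\begin{equation}\label{choiceR}
R^Ce^{-\kappa R/2}\le\tfrac12,
\end{equation}
where $C$ is the constant in \eqref{mass}. Put $\epsilon_0=e^{-2\kappa R}$.

\begin{proof}[Proof of Theorem \ref{thm-small}]
After discarding an invariant null set, we may assume that $c$ is Borel and satisfies all its identities everywhere. Let $S$ be the set where it is non-zero. Choose $z(x)$ by Lemma \ref{choose}, and write $\phi_x=\phi_{z(x)}$.

Fix, once and for all, a filling of each reduced cycle of $E$ of dimension at most $k$. For $\sigma\in\Sigma_j$ with $j\le k$, define $h_x(\sigma)$ inductively as the chosen filling of the cycle
\[
\sigma-\phi_x(\sigma)-h_x(\partial\sigma),
\]
and put $h_x(\gamma\sigma)=\gamma h_{\gamma^{-1}x}(\sigma)$. Then $1-\phi_x=\partial h_x+h_x\partial$. By induction, for each representative $\sigma$ the chain $h_x(\sigma)$ lies in a finite set which is independent of $X$, $c$ and $x$.

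Define cochains of degrees $k$ and $k-1$ by
\[
c'(\sigma,x)=c(\phi_x(\sigma),x),\qquad b'(\tau,x)=c(h_x(\tau),x).
\]
Since $c$ is a cocycle, $c'=c-\delta b'$. The cochain $c'$ vanishes outside $S^*$. Therefore
\[
|c'|\le e^{-\kappa R}|c|,\qquad|b'|\le C_R|c|.
\]

Repeating the construction gives cocycles $c_0=c$ and $c_{i+1}=c_i-\delta b_i$, with
\[
|c_i|\le e^{-i\kappa R}|c|,\qquad|b_i|\le C_Re^{-i\kappa R}|c|.
\]
By the Borel--Cantelli lemma, for each simplex and almost every $x$, only finitely many of the $c_i$ and $b_i$ are non-zero. So $b=\sum b_i$ is defined, and it satisfies $\delta b=c$ and $|b|\le2C_R|c|$. Since $R$ is now fixed, this is the required bound.

Suppose finally that $A=\R$ and that $c$ is bounded. By \eqref{mass}, we have $\|c_i\|_\infty\le R^{Ci}\|c\|_\infty$, and so $\|b_i\|_\infty\le C_RR^{Ci}\|c\|_\infty$. Together with the bound on $|b_i|$ and \eqref{choiceR}, this gives $\|b_i\|_2\le C_R2^{-i}\|c\|_\infty$. Hence $b$ has values in $L^2(X)$.
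\end{proof}

\section{Proof of Theorem \ref{thm-circle}}

\subsection{Real coefficients}

\begin{proposition}\label{real}
Let $X$ be any ergodic probability measure preserving action of $\Gamma$, and consider the map
\[
H^k(\Gamma,\R)\to H^k_\meas(X,\R).
\]
For $k\le r-1$ it is injective, and its image contains the class of every bounded cocycle. For $k\le r-2$ it is bijective.
\end{proposition}

\begin{proof}
By Theorem \ref{thm-BS}, the inclusion of the constants gives an isomorphism $H^k(\Gamma,\R)\cong H^k(\Gamma,L^2(X,\R))$ for $k\le r-1$. This proves the assertion about bounded cocycles. For the rest, note that truncation replaces any real cochain by a bounded one, changing it only on a set of arbitrarily small size.

Suppose that a constant $k$-cocycle $c$ equals $\delta b$, with $b$ measurable. Let $b'$ be a truncation of $b$. The cocycle $c-\delta b'=\delta(b-b')$ is bounded, and we can make its size less than $\epsilon_0$. By Theorem \ref{thm-small} it has a square integrable primitive. So $c$ has one too, and its class in $H^k(\Gamma,\R)$ is zero.

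Now let $k\le r-2$, and let $c$ be a measurable $k$-cocycle with truncation $c'$. The $(k+1)$-cocycle $\delta c'=\delta(c'-c)$ is bounded, of size at most $C|c-c'|$. When $|c-c'|$ is small, Theorem \ref{thm-small} gives a square integrable cochain $b$ with $\delta b=\delta c'$ and $|b|\le C|c-c'|$. Then $c'-b$ is a square integrable cocycle. It differs from $c$ by a cocycle of size at most $C|c-c'|$, which is a coboundary by another application of Theorem \ref{thm-small}.
\end{proof}

\subsection{Conclusion}
The map $\R\to\T$ has a Borel section, so there is an exact sequence
\[
0\to L^0(X,\Z)\to L^0(X,\R)\to L^0(X,\T)\to0.
\]
Its long exact sequence contains the terms
\begin{multline*}
H^k_\meas(X,\Z)\to H^k_\meas(X,\R)\to H^k_\meas(X,\T)\\
\to H^{k+1}_\meas(X,\Z)\to H^{k+1}_\meas(X,\R).
\end{multline*}
Let $k\le r-2$. Theorem \ref{thm-main} identifies the first and fourth terms with $H^k_\Gamma(X,\Z)$ and $H^{k+1}_\Gamma(X,\Z)$. Proposition \ref{real} identifies the second with $H^k(\Gamma,\R)$. By Theorem \ref{thm-main}, every class in the fourth term is represented by a bounded cocycle. So Proposition \ref{real} shows that the last map takes values in the subgroup $H^{k+1}(\Gamma,\R)$. This is the sequence of Theorem \ref{thm-circle}. \qed

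\end{document}
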